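\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\NH}{{\mathbb{H}}}
\newcommand{\SR}{{\mathcal{R}}}
\newcommand{\SK}{{\mathcal{K}}}
\newcommand{\Id}{{\operatorname{Id}}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{question}[proposition]{Question}

\title{Cusp inflation and 2-negative curvature operators on four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 53C20. Secondary: 53C21, 57K40.}

\begin{document}

\begin{abstract}
A curvature operator is 2-negative if the sum of its two largest eigenvalues is negative. We prove that every closed smooth 4-manifold has a metric with this property. In dimension four this strengthens both Lohkamp's theorem on negative Ricci curvature and Seshadri's theorem on negative isotropic curvature.\\

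On the 4-sphere we obtain more: five of the six eigenvalues are negative, and the sixth is at most an arbitrarily small fraction of each of their absolute values. We also construct simply connected examples in dimensions five and six.\\

The main tool is a deformation of hyperbolic cusps that we call inflation. It allows us to close a cusp with any 2-negative manifold that has convex torus boundary.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction} \label{sec:introduction}

\subsection{An overview of negative curvature conditions}

Some upper bounds on curvature constrain the topology of a closed manifold and some do not. Locating the border between the two kinds is a basic problem; see \cite{Gr,Lo2} for background.

\subsubsection{Rigid and flexible conditions}

By the Cartan--Hadamard theorem, a closed manifold with negative sectional curvature is aspherical. In particular, it is never simply connected.

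Negative Ricci curvature behaves in the opposite way. L. Z. Gao and S.-T. Yau \cite{GY} showed that it can be achieved on every closed $3$-manifold, and R. Brooks \cite{Br} gave a second proof using hyperbolic orbifolds. J. Lohkamp \cite{Lo1} extended the result to all dimensions $n \geq 3$. In dimension four, H. Seshadri \cite{Se} proved the analogous statement for negative isotropic curvature on orientable manifolds.

\subsubsection{Eigenvalues of the curvature operator}

Let $\SR: \wedge^2 TM \to \wedge^2 TM$ be the curvature operator, normalised to be the identity on the unit sphere. Write $\mu_1 \geq \mu_2 \geq \cdots$ for its eigenvalues.
\begin{definition}
Let $k \in [1,2]$ be a real number. A metric has \textbf{$k$-negative curvature operator} if $\mu_1 + (k-1)\mu_2 < 0$ at every point.
\end{definition}
The condition becomes weaker as $k$ grows. For $k=1$ it implies negative sectional curvature. For $k=2$ it still forces all eigenvalues but one to be negative.

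On the positive side, passing from $k=1$ to $k=2$ adds no new manifolds. A closed manifold with $2$-positive curvature operator is diffeomorphic to a spherical space form, as shown by H. Chen \cite{Ch} in dimension four and by C. B\"ohm and B. Wilking \cite{BW} in general. We study the negative side:
\begin{question} \label{quest:main}
Does a $2$-negative curvature operator restrict the topology of a closed manifold? Can a sphere have one?
\end{question}
In dimension three the condition is equivalent to negative Ricci curvature, so the answer is given by Gao and Yau. From dimension four onwards it is much stronger, and we know of no closed simply connected example in the literature.

\subsection{Statement of the main result}

We settle Question \ref{quest:main} in dimension four.
\begin{theorem} \label{thm:main}
Let $3/2 < k \leq 2$. Every closed smooth $4$-manifold admits a metric with $k$-negative curvature operator.
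\end{theorem}
Orientability is not required. A more general statement appears as Theorem \ref{thm:general}.

An operator is $2$-negative if and only if its trace on each $2$-dimensional subspace is negative. Taking subspaces spanned by decomposable bivectors, we obtain:
\begin{corollary}
Every closed smooth $4$-manifold admits a metric such that $\sec(\sigma_1) + \sec(\sigma_2) < 0$ whenever $\sigma_1$ and $\sigma_2$ are tangent planes at the same point that are orthogonal as bivectors.
\end{corollary}
These metrics have negative Ricci curvature. They also have negative isotropic curvature, because the real and imaginary parts of an isotropic complex bivector are orthogonal and have equal length. Theorem \ref{thm:main} therefore contains the existence theorems of Lohkamp and Seshadri for closed $4$-manifolds.

As in the three-dimensional work \cite{GY,Br}, hyperbolic geometry is the initial source of negative curvature. We place the hyperbolic link complement found by D. Ivan\v{s}i\'c \cite{Iv1} inside a chart of $M$. The rest of $M$ has no handles of top index, and we give it a metric with convex boundary. The two pieces cannot be glued as they are, since the convex boundary expands much faster than the cusp sections do. The new step, \emph{inflation}, removes this difficulty. By allowing positive curvature in one plane at a time, we make the cusp sections expand as fast as we like (Proposition \ref{prop:inflation}).

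\subsection{Further applications}

\subsubsection{The four-sphere}

For some manifolds the full range of $k$ is available.
\begin{theorem} \label{thm:sphere}
For every $k \in (1,2]$, the standard $S^4$ admits a metric with $k$-negative curvature operator. The same holds for every closed Dehn filling of a finite-volume hyperbolic $4$-manifold with torus cusp sections.
\end{theorem}
For $S^4$ this is sharp, since Cartan--Hadamard excludes $k=1$.

\subsubsection{Dimensions 5 and 6}

Theorem \ref{thm:main} supplies the handles needed in the next two dimensions.
\begin{theorem} \label{thm:56}
There are closed simply connected manifolds of dimensions $5$ and $6$ with $2$-negative curvature operator. Every finitely presented group is the fundamental group of a closed $5$-manifold with $2$-negative curvature operator.
\end{theorem}

\subsubsection{What remains open}

We do not know whether Theorem \ref{thm:main} holds for $1 < k \leq 3/2$. Nor do we know whether $S^n$ has a metric with $2$-negative curvature operator for any $n \geq 5$. Remark \ref{rem:higher} gives a sufficient condition in terms of hyperbolic manifolds.

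\subsection{Structure of the paper}

Section \ref{sec:operators} collects linear algebra and curvature formulas, and Section \ref{sec:gluing} explains how to glue metrics. In Section \ref{sec:mainProof} we deduce Theorem \ref{thm:main} from two Propositions, which are proven in Sections \ref{sec:inflation} and \ref{sec:handles}. Theorems \ref{thm:sphere} and \ref{thm:56} are the subject of Sections \ref{sec:Dehn} and \ref{sec:56}.

\section{Curvature operators} \label{sec:operators}

From now on we fix $\varepsilon \in (0,1]$ and set $k = 1+\varepsilon$. This Section records the properties of the corresponding cone of operators (Subsection \ref{ssec:linearAlgebra}) and the curvature of the model metrics we use (Subsection \ref{ssec:formulas}).

\subsection{Linear algebra} \label{ssec:linearAlgebra}

\begin{definition}
A symmetric operator on a Euclidean space $E$ is \textbf{admissible} if $\dim(E) \leq 1$ or if its two largest eigenvalues satisfy $\mu_1 + \varepsilon\mu_2 < 0$. A metric is \textbf{admissible} if its curvature operator is admissible at every point.
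\end{definition}
With this convention, all metrics on curves and surfaces are admissible.

\begin{lemma} \label{lem:linearAlgebra}
The following statements hold:
\begin{itemize}
\item[i.] The admissible operators form an open convex cone.
\item[ii.] If $T$ is admissible, so is every $T' \leq T$, and so is every diagonal block of $T$ with respect to an orthogonal splitting.
\item[iii.] Let $\SK$ be a compact set of admissible operators on $E' \neq 0$, and let $C>0$. There are $\eta,\Lambda > 0$ such that the operator
\[ \begin{pmatrix} T & B \\ B^* & N \end{pmatrix} \]
on $E' \oplus E''$ is admissible whenever $T$ is $\eta$-close to $\SK$, $|B| \leq C$, and $N \leq -\Lambda$.
\end{itemize}
\end{lemma}
\begin{proof}
The functions $\mu_1$ and $\mu_1+\mu_2$ are maxima of linear functions, so $(1-\varepsilon)\mu_1 + \varepsilon(\mu_1+\mu_2)$ is convex. This gives (i). Item (ii) follows from the min-max principle.

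For (iii), choose $\eta$ so that $T_0 + 2\eta$ is admissible for all $T_0 \in \SK$. We have $2\langle x,By \rangle \leq \eta|x|^2 + C^2|y|^2/\eta$. The block operator is therefore bounded above by
\[ (T_0+2\eta) \oplus (C^2/\eta - \Lambda)\Id \]
for some $T_0 \in \SK$. Let $\Lambda \to \infty$. If $\dim(E') \geq 2$, the two largest eigenvalues of this operator are eventually those of $T_0+2\eta$. If $\dim(E')=1$, the largest stays bounded and the second tends to $-\infty$. In both cases we conclude by (ii).
\end{proof}

\subsection{Curvature formulas} \label{ssec:formulas}

Consider a metric $dt^2 + g_t$ on the product of a manifold $\Sigma$ with an interval. The \textbf{shape operator} of a slice, with respect to $\partial_t$, is $A = \frac{1}{2} g_t^{-1}\dot g_t$. Split the bivectors as $\wedge^2 T\Sigma \oplus (\partial_t \wedge T\Sigma)$. By the Gauss and Riccati equations, the diagonal blocks of $\SR$ are
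\begin{equation} \label{eq:blocks}
\SR^{g_t} - \wedge^2 A \qquad \text{and} \qquad -\dot A - A^2 = -\tfrac{1}{2} g_t^{-1}\ddot g_t + A^2,
\end{equation}
where $\wedge^2A(v \wedge w) = Av \wedge Aw$. We call them the \emph{tangential} and \emph{normal} blocks. By the Codazzi equation, the off-diagonal block is the skew-symmetrised covariant derivative of $A$ along the slice.

We use three standard families of metrics.

\subsubsection{Warped products} \label{sssec:warped}

For $dt^2 + f(t)^2\gamma$, the off-diagonal block vanishes. The diagonal blocks are $(\SR^\gamma - \dot f^2)/f^2$ and $-\ddot f/f$.

\subsubsection{Diagonal metrics} \label{sssec:diagonal}

For $dt^2 + \sum_i f_i(t)^2dx_i^2$, the coordinate bivectors are eigenvectors of $\SR$. The eigenvalue of $\partial_t \wedge \partial_i$ is $-\ddot f_i/f_i$, and that of $\partial_i \wedge \partial_l$ is $-\dot f_i \dot f_l/(f_if_l)$. These metrics are invariant under all translations in $x$, so they descend to the quotient by any lattice.

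\subsubsection{Hyperbolic extensions} \label{sssec:extension}

Let $(D,h)$ be a Riemannian $j$-manifold, with $j<n$. Write $\rho$ for the distance to the origin in $\NH^{n-j}$. Following the terminology of \cite{On}, the \textbf{hyperbolic extension} of $h$ is the metric
\[ \cosh^2\!\rho \; h + g_{\NH^{n-j}} \qquad \text{on } D \times \NH^{n-j}. \]
Its curvature operator equals $(\SR^h - \sinh^2\!\rho)/\cosh^2\!\rho$ on $\wedge^2TD$, and $-\Id$ on the orthogonal complement. The hyperbolic extension of $\NH^j$ is $\NH^n$.

\section{Gluing along convex hypersurfaces} \label{sec:gluing}

All manifolds in this Section have dimension $n \geq 3$. We first show that an upward jump of a positive shape operator can be smoothed. We then use this to put convex boundaries in a normal form.

\subsection{The gluing lemma}

The proof below adapts the cubic interpolation that G. Perelman \cite{Pe} used for positive Ricci curvature.
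\begin{lemma} \label{lem:gluing}
Let $X_-$ and $X_+$ be manifolds with admissible metrics, glued by an isometry along a compact union $\Sigma$ of boundary components. Let $A_\pm$ be the shape operator of $\Sigma$ in $X_\pm$, both taken with respect to the normal that points from $X_-$ to $X_+$. Suppose that
\[ 0 < A_- < A_+. \]
Then $X_- \cup X_+$ has a smooth admissible metric that agrees with the given ones outside of any prescribed neighbourhood of $\Sigma$.
\end{lemma}
\begin{proof}
In normal coordinates the glued metric is $dt^2+g_t$. The family $g_t$ is continuous, and smooth on each side of $t=0$. Write $\dot g_\pm$ for its one-sided derivatives there.

For small $\delta>0$, replace $g_t$ on $[-\delta,\delta]$ by the cubic polynomial $G_t$ with the same values and first derivatives at $\pm\delta$. The quadratic polynomial
\[ q_t = g_0 + t\dot g_- + \frac{(t+\delta)^2}{4\delta}(\dot g_+ - \dot g_-) \]
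has the correct endpoint values up to $O(\delta^2)$, and the correct endpoint derivatives up to $O(\delta)$. Hence $\partial_t^i(G_t-q_t) = O(\delta^{2-i})$ for $i=0,1,2$, in every $C^l(\Sigma)$-norm.

Set $u = (t+\delta)/(2\delta) \in [0,1]$ and $A_u = (1-u)A_- + uA_+$. By Equation \eqref{eq:blocks}, the tangential and normal blocks of $dt^2+G_t$ are
\[ \SR^{g_0} - \wedge^2A_u + O(\delta) \qquad \text{and} \qquad -\frac{A_+-A_-}{2\delta} + O(1). \]
The off-diagonal block is $O(1)$. Since $A_u \geq A_- > 0$, we have
\[ A_u \otimes A_u - A_- \otimes A_- = (A_u-A_-) \otimes A_u + A_- \otimes (A_u-A_-) \geq 0, \]
and thus $\SR^{g_0} - \wedge^2A_u \leq \SR^{g_0} - \wedge^2A_-$. The right-hand side is a diagonal block of the curvature operator of $X_-$. By Lemma \ref{lem:linearAlgebra} (ii), the operators $\SR^{g_0} - \wedge^2A_u$ form a compact admissible family. Item (iii) then shows that $dt^2+G_t$ is admissible on $[-\delta,\delta]$ if $\delta$ is small.

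Fix such a $\delta$ and extend $G_t$ by $g_t$. The resulting metric is $C^1$, and $\ddot G_t$ jumps only at $\pm\delta$. Mollify $G_t$ in the variable $t$, at scale $\sigma$, and use a fixed cut-off to confine the change to $[-2\delta,2\delta]$. As $\sigma \to 0$, the changes in $G_t$ and $\dot G_t$ tend to zero with all their derivatives along $\Sigma$. The same is true for $\ddot G_t$ at distance more than $\sigma$ from the jumps.

Within distance $\sigma$ of a jump, the new second derivative is a convex combination of the two one-sided values, up to $o(1)$. The curvature depends affinely on $\ddot G_t$. It is therefore $o(1)$-close to a convex combination of the two one-sided curvature operators. By Lemma \ref{lem:linearAlgebra} (i), it is admissible for small $\sigma$.
\end{proof}

\subsection{Prescribing the end}

A metric on a compact manifold $W$ is \textbf{convex} if the shape operator of $\partial W$, with respect to the outward normal, is positive definite. The next Lemma uses a slow interpolation inside an expanding collar, in the manner of \cite{FJ}. Related extension results for negative curvature appear in \cite{WZ}.
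\begin{lemma} \label{lem:collar}
Let $W$ have a convex admissible metric and let $\gamma$ be any metric on $\partial W$. Then $\widehat W = W \cup (\partial W \times [0,\infty))$ has an admissible metric such that:
\begin{itemize}
\item On $W$, away from a prescribed neighbourhood of $\partial W$, it is a constant multiple of the given one.
\item On $\partial W \times [T,\infty)$, for some $T>0$, it equals $dt^2 + \sinh^2\! t \; \gamma$.
\end{itemize}
\end{lemma}
\begin{proof}
Scale $W$ up until its shape operator is less than $\Id$ and its boundary metric $\gamma^0$ satisfies $\SR^{\gamma^0} < \Id$. Choose a smooth path of metrics $(\gamma^u)_{u \geq 0}$ that equals $\gamma^0$ for $u \leq 1$ and $\gamma/4$ for $u \geq 2$. Choose a cut-off $\chi$ that equals $0$ for $u \leq 1$ and $1$ for $u \geq 2$. For large $R$, endow $\partial W \times [0,\infty)$ with
\[ dt^2 + e^{2t}\gamma_t, \qquad \gamma_t := \left(1-\chi(t/R)e^{-2t}\right)^2 \gamma^{t/R}. \]
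This has the desired form for $t \geq T := 2R$. For $t \leq R$ it has negative curvature operator, by Subsection \ref{sssec:warped}.

For $t \geq R$ we have $A = \Id + O(1/R)$ and $\dot A = O(1/R)$. The curvature of the slices and the off-diagonal block are $O(e^{-R})$. Thus $\SR$ converges uniformly to $-\Id$ on this region as $R \to \infty$.

The shape operator at $t=0$ is $\Id$, so Lemma \ref{lem:gluing} applies with $X_- = W$.
\end{proof}

\section{Proof of the main Theorem} \label{sec:mainProof}

We cut the manifold into a hyperbolic piece and a handlebody. After stating what we need from each of them, we assemble the two and argue by induction on the dimension.

\subsection{The general statement}

\begin{definition}
Take a connected, complete, non-compact hyperbolic manifold of finite volume, all of whose cusp sections are tori. Removing disjoint open horospherical neighbourhoods of the cusps leaves a compact manifold, which we call a \textbf{hyperbolic core}.
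\end{definition}
The boundary of a hyperbolic core is a union of flat tori. Its shape operator with respect to the \emph{inward} normal is $\Id$.

\begin{definition}
An \textbf{$S$-ball} in a Riemannian $j$-manifold is a closed domain in its interior that is homothetic to the ball of radius $S$ in $\NH^j$. The dimension $j$ is \textbf{good} if, for every $S>0$, the standard sphere $S^j$ has an admissible metric containing an $S$-ball.
\end{definition}
Dimensions $1$ and $2$ are good, since admissibility is vacuous there.

\begin{theorem} \label{thm:general}
Let $n \geq 3$ and $\varepsilon > (n-2)/n$. Let $M = N \cup_\partial W$ be a closed $n$-manifold such that:
\begin{itemize}
\item $N$ is diffeomorphic to a hyperbolic core.
\item $W$ is built from handles of index at most $d<n$, and the dimensions $1,\cdots,d$ are good.
\end{itemize}
Then, for every $S>0$, $M$ has an admissible metric containing an $S$-ball.
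\end{theorem}

\subsection{The two ingredients}

The first Proposition is the inflation of the cusps. Its content is that the scale-invariant quantity $ap$, which equals $1$ for the hyperbolic metric, can be made arbitrarily large.
\begin{proposition} \label{prop:inflation}
Let $n \geq 3$ and $\varepsilon > (n-2)/n$. Let $N$ be an $n$-dimensional hyperbolic core with boundary metric $\gamma$, and let $L>0$. There are an admissible metric on $N$ and constants $a,p>0$, with $ap>L$, such that:
\begin{itemize}
\item The boundary metric is $a^2\gamma$.
\item The shape operator of $\partial N$, with respect to the inward normal, is at least $p\,\Id$.
\end{itemize}
\end{proposition}

The second one deals with the handlebody.
\begin{proposition} \label{prop:handles}
Let $W$ be a non-empty compact manifold of dimension $n \geq 3$, built from handles of index at most $d<n$. Suppose that the dimensions $1,\cdots,d$ are good. Then, for every $S>0$, $W$ has a convex admissible metric containing an $S$-ball.
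\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:general} assuming Propositions \ref{prop:inflation} and \ref{prop:handles}]
Let $\gamma$ be the flat metric on $\partial N = \partial W$. Apply Proposition \ref{prop:handles} and then Lemma \ref{lem:collar} to $W$. Cut $\widehat W$ along a slice $t=T$ in the interior of the standard end. This yields an admissible metric on $W$ containing an $S$-ball. Its boundary metric is $\sinh^2\! T \; \gamma$ and its outward shape operator is $\coth T \; \Id$.

Apply Proposition \ref{prop:inflation} with $L = \cosh T$. Then multiply all lengths in $W$ by $a/\sinh T$. The two boundary metrics now agree, and the outward shape operator of $W$ is
\[ \frac{\cosh T}{a}\,\Id \,<\, p\,\Id. \]
We conclude by Lemma \ref{lem:gluing}, with $X_- = W$ and $X_+ = N$.
\end{proof}

\subsection{Dimensions 3 and 4}

We need one result from the topology of hyperbolic manifolds.
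\begin{theorem}[Ivan\v{s}i\'c] \label{thm:Ivansic}
The standard smooth $S^4$ is obtained from a hyperbolic core with five boundary components by gluing a copy of $D^2 \times T^2$ to each of them.
\end{theorem}
The example is constructed in \cite{Iv1} and its smooth structure is identified in \cite{Iv2}. See also \cite{Sa}, and \cite{Ma} for an explicit description of the five tori.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $\varepsilon > 1/2$. The sphere $S^3$ is the union of a solid torus and the exterior of the figure-eight knot, which is a hyperbolic core \cite{Ri}. Theorem \ref{thm:general}, with $n=3$, shows that dimension $3$ is good.

Let $M$ be a closed $4$-manifold, which we may assume connected. The core $N$ of Theorem \ref{thm:Ivansic} misses a point of $S^4$. It therefore embeds in $\R^4$, and hence in a chart of $M$. Let $W$ be the closure of its complement. Every component of $W$ has non-empty boundary, so $W$ has a handle decomposition without $4$-handles. Theorem \ref{thm:general} applies with $n=4$ and $d=3$.
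\end{proof}

Taking $M=S^4$ in this proof gives:
\begin{corollary} \label{cor:good}
If $\varepsilon > 1/2$, the dimensions $1$, $2$, $3$ and $4$ are good.
\end{corollary}

\begin{remark} \label{rem:higher}
Suppose that, for each $j = 5,\cdots,n$, some $j$-dimensional hyperbolic core embeds smoothly in $\R^j$. Then the same induction shows that every closed $n$-manifold has a metric with $2$-negative curvature operator. We do not know whether such cores exist.
\end{remark}

\section{Inflating a cusp} \label{sec:inflation}

In this Section we prove Proposition \ref{prop:inflation}. For a diagonal metric of non-positive curvature, the slopes $\dot f_i$ can only decrease as one moves down the cusp. Admissibility allows one slope to increase, at the cost of a small loss in the others. We take turns among the directions, and the gains outweigh the losses.

\subsection{The model metrics}

Set $m = n-1$. The hypothesis on $\varepsilon$ reads $\varepsilon > (m-1)/(m+1)$. We can thus choose $\beta$ such that
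\begin{equation} \label{eq:beta}
0 < \beta < \frac{1}{m}, \qquad \frac{1-\beta}{1+\beta} < \varepsilon.
\end{equation}
Fix a component $\Sigma$ of $\partial N$. Write it as the quotient of $\R^m$ by a lattice, with $\gamma = \sum dx_l^2$. For $i=1,\cdots,m$ and positive constants $c_{il}$, consider the metric of Kasner type
\[ K_i := dt^2 + c_{ii}^2\, t^{2\beta}dx_i^2 + t^{2(1+\beta)} \sum_{l \neq i} c_{il}^2\, dx_l^2 \qquad \text{on } \Sigma \times (0,\infty). \]

\begin{lemma} \label{lem:Kasner}
$K_i$ is admissible. The shape operators of its slices satisfy $\beta/t \leq A < 2/t$.
\end{lemma}
\begin{proof}
By Subsection \ref{sssec:diagonal}, the eigenvalues of $t^2\SR$ are:
\begin{itemize}
\item $\beta(1-\beta)$, on $\partial_t \wedge \partial_i$.
\item $-\beta(1+\beta)$, on $\partial_t \wedge \partial_l$ and $\partial_i \wedge \partial_l$, for $l \neq i$.
\item $-(1+\beta)^2$, on the remaining coordinate bivectors.
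\end{itemize}
Admissibility is then the second inequality in \eqref{eq:beta}. The eigenvalues of $A$ are $\beta/t$ and $(1+\beta)/t$.
\end{proof}

\subsection{Cycling through the directions}

\begin{proof}[Proof of Proposition \ref{prop:inflation}]
Let $\tau \in (0,1)$ be a small parameter, the same for all boundary components. Define
\[ t_1 := 2, \qquad t_{i+1} := \frac{2\tau}{\beta}\, t_i. \]
Let $C_i$ be the cylinder $\Sigma \times [\tau t_i,t_i]$ with the metric $K_i$. We call $t=t_i$ its top and $t = \tau t_i$ its bottom. Attach the top of $C_1$ to $N$, and the top of $C_{i+1}$ to the bottom of $C_i$. The constants $c_{il}$ are chosen successively so that the identity of $\Sigma$ is an isometry at each junction.

By Lemma \ref{lem:Kasner}, the shape operator at the top of $C_i$ is positive and less than $2/t_i$. At the bottom it is at least $\beta/(\tau t_i) = 2/t_{i+1}$. The inward shape operator of $N$ is $1 = 2/t_1$. Lemma \ref{lem:gluing} therefore applies at each junction, with the newly attached cylinder as $X_-$. We obtain an admissible metric on $N \cup C_1 \cup \cdots \cup C_m \cong N$.

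From the top to the bottom of $C_i$, lengths are multiplied by $\tau^\beta$ in the direction $x_i$, and by $\tau^{1+\beta}$ in the other directions. Each direction is the distinguished one exactly once. The final boundary metric is thus $a^2\gamma$, and its shape operator is at least $p$, where
\[ a = \tau^{m-1+m\beta}, \qquad p = \frac{2}{t_{m+1}} = \left(\frac{\beta}{2\tau}\right)^m. \]
Since $m\beta<1$, the product $ap = (\beta/2)^m\, \tau^{m\beta-1}$ tends to infinity as $\tau \to 0$.
\end{proof}

\begin{remark}
For $n=4$, the Gauss--Bonnet integrand of $K_i$ is a positive multiple of $3\beta-1$. It is negative precisely in the range where the construction gains. In Theorem \ref{thm:general}, this negative contribution balances the large positive contribution of an $S$-ball.
\end{remark}

\section{Convex handlebodies} \label{sec:handles}

In this Section we prove Proposition \ref{prop:handles}, one handle at a time. The core of a $j$-handle will be the complement of an $S$-ball in $S^j$, and the handle will be cut out of its hyperbolic extension.

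\subsection{Preparing the core}

The hyperbolic extension adds eigenvalues equal to $-1$. For these to compensate the positive curvature of the core, that curvature has to be small.
\begin{lemma} \label{lem:core}
Suppose that $j$ is good, and let $S>0$. Then $S^j$ has a metric $h$ such that:
\begin{itemize}
\item It contains an isometric copy of the ball of radius $S$ in $\NH^j$.
\item Its hyperbolic extension to any dimension $n > j$, with $n \geq 3$, is admissible.
\end{itemize}
\end{lemma}
\begin{proof}
For $j=1$ take a long circle. For $j \geq 2$, start with an admissible metric containing the hyperbolic ball $dr^2 + \sinh^2\! r \; g_{S^{j-1}}$ of radius $S+1$.

Let $\lambda>0$ be small. We replace $\sinh r$ by a smooth function $f$ on an interval $[r_0,S+1]$ such that:
\begin{itemize}
\item $f(r) = \lambda\sinh((r-r_0)/\lambda)$ for $r \leq r_0+\lambda S$.
\item $f(r) = \sinh r$ near $S+1$.
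\item $f'' > 0$ for $r > r_0$.
\end{itemize}
To see that $f$ exists, note that it has to rise from $\lambda\sinh S$ to $\sinh(S+1)$, while its slope rises from $\cosh S$ to $\cosh(S+1)$. We are free to choose $r_0$ so that the slope of the secant lies strictly between these two slopes. A strictly convex interpolation then exists.

Since $f'>1$ for $r>r_0$, the modified ball has negative curvature operator. Now multiply all lengths in $S^j$ by $1/\lambda$, and call the result $h$. This metric is admissible and contains the hyperbolic ball of radius $S$. Outside of the modified ball, the curvature has been multiplied by $\lambda^2$. For small $\lambda$ we therefore have $\mu_1 < \varepsilon$ everywhere.

By Subsection \ref{sssec:extension}, the eigenvalues of the extension are $-1$ and
\[ \nu_i = \frac{\mu_i - \sinh^2\!\rho}{\cosh^2\!\rho} \leq \frac{\mu_i}{\cosh^2\!\rho}. \]
If the largest is $-1$, there is nothing to prove. Otherwise the two largest are $(\nu_1,-1)$ or $(\nu_1,\nu_2)$. Admissibility follows from $\mu_1 < \varepsilon$ in the first case, and from $\mu_1+\varepsilon\mu_2<0$ in the second.
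\end{proof}

\subsection{Attaching a handle}

\begin{lemma} \label{lem:handle}
Let $W$ be a compact manifold of dimension $n \geq 3$ with a convex admissible metric. Let $W'$ be obtained from $W$ by attaching a handle of index $j$, where $1 \leq j < n$ is good. Then $W'$ has a convex admissible metric. On $W$, away from a prescribed neighbourhood of $\partial W$, it is a constant multiple of the given one.
\end{lemma}
The proof has three steps.

\subsubsection{A hyperbolic sector over the attaching region}

Let $V$ be the closed $\pi/4$-neighbourhood of the great sphere $S^{j-1}$ in the unit sphere $S^{n-1}$. Identify $V$ with $S^{j-1} \times D^{n-j}$, equivariantly for $O(j) \times O(n-j)$. Choose a metric $\gamma$ on $\partial W$ for which the attaching map $V \to \partial W$ is isometric, and apply Lemma \ref{lem:collar}. The region $V \times [T,\infty) \subset \widehat W$ is then a sector of $\NH^n$, written in polar coordinates.

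We also regard $\NH^n$ as the hyperbolic extension of $\NH^j$. Write $s$ for the distance to the origin in $\NH^j$. In the hyperboloid model, a point has coordinates
\[ (\cosh\rho \cosh s,\; \cosh\rho \sinh s \cdot v,\; \sinh\rho \cdot w), \qquad v \in S^{j-1}, \; w \in S^{n-j-1}. \]
Its distance $t$ to the origin and its angle $\psi$ with $\NH^j$ therefore satisfy
\begin{equation} \label{eq:Fermi}
\cosh t = \cosh\rho \, \cosh s, \qquad \tan\psi = \frac{\tanh\rho}{\sinh s}.
\end{equation}
It follows that, for $S = T+2$, the whole region $\{s \geq S-1\}$ of $\NH^n$ lies in our sector.

\subsubsection{Replacing the core}

Let $h$ be given by Lemma \ref{lem:core} for this $S$. Let $D \subset S^j$ be the complement of the open hyperbolic ball of radius $S$. By the disc theorem, the polar identification $\partial D \cong S^{j-1}$ extends to a diffeomorphism $D \cong D^j$.

Remove $\{s>S\}$ from $\widehat W$, and glue in $D \times \NH^{n-j}$ with the hyperbolic extension of $h$. Call the result $Z$. Near $\{s=S\}$, the metrics on both sides are restrictions of the hyperbolic extension of $(S^j,h)$. The metric on $Z$ is thus smooth and admissible.

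\subsubsection{Finding a convex boundary}

Extend $\cosh s$ from the hyperbolic ball to a smooth positive function $\Phi$ on $S^j$. Define $U = \cosh t$ on what remains of $\partial W \times [T,\infty)$, and $U = \Phi\cosh\rho$ on $D \times \NH^{n-j}$. By Equation \eqref{eq:Fermi}, $U$ is smooth. For large $c$, let $Z_c \subset Z$ be the compact domain bounded by $\{U=c\}$.

In the old part, $\partial Z_c$ is a level set of $t$, so its shape operator is positive. In the new part, $\rho$ tends uniformly to infinity along $\partial Z_c$ as $c \to \infty$. The metric there is
\[ g = d\rho^2 + \cosh^2\!\rho \; h + \sinh^2\!\rho \; g_{S^{n-j-1}}. \]
The fixed function $\log\Phi$ has gradient and Hessian of size $O(e^{-\rho})$ with respect to $g$. Consequently,
\[ d\log U = d\rho + O(e^{-\rho}), \qquad \nabla^2\log U = g - d\rho^2 + O(e^{-\rho}). \]
The principal curvatures of $\partial Z_c$ therefore tend to $1$, and $Z_c$ is convex for large $c$.

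It remains to identify $Z_c$. Its new part is $\{\cosh\rho \leq c/\Phi\} \cong D^j \times D^{n-j}$. Its old part is obtained from the truncation of $\widehat W$ at $\cosh t = c$, which is a copy of $W$, by removing
\[ \{s>S, \; \cosh\rho\cosh s \leq c\}. \]
This set is the product of $S^{j-1}$ with a half-ball, and it meets the boundary in a tubular neighbourhood of the attaching sphere. Removing it pushes that neighbourhood inwards to $\{s=S\}$, where the new part is attached. All these identifications are equivariant for $O(j) \times O(n-j)$, so the framing is the prescribed one. Hence $Z_c \cong W'$, and Lemma \ref{lem:handle} is proven. \hfill$\Box$

\begin{proof}[Proof of Proposition \ref{prop:handles}]
Endow each $0$-handle with the metric of a hyperbolic ball of radius $S+1$. Attach the remaining handles using Lemma \ref{lem:handle}. At each step we confine the modification to the complement of the concentric balls of radius $S$, which therefore survive up to scale.
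\end{proof}

\section{Dehn filling in dimension four} \label{sec:Dehn}

Here we prove Theorem \ref{thm:sphere}. A cusp can be filled with non-positive curvature when the filling curve is longer than $2\pi$; this is the argument of Gromov and Thurston, see \cite{BH,Sc}. We reduce to that situation by inflating only the direction of the filling curve. Losses in the other directions are now harmless, so every $\varepsilon>0$ is allowed.

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
By Theorem \ref{thm:Ivansic}, it suffices to treat Dehn fillings. Let $\Sigma = \R^3/\Lambda$ be a boundary component of a hyperbolic core $N$. Up to diffeomorphism, gluing $D^2 \times T^2$ to $\Sigma$ is determined by the primitive vector $v \in \Lambda$ that represents the meridian. Choose orthonormal coordinates with $v = (\ell,0,0)$, $\ell>0$.

Fix $\kappa > \max\{2,1/(2\varepsilon)\}$ and $t_1>\kappa$. On $C = \Sigma \times [t_0,t_1]$ consider
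\[ dt^2 + (t/t_1)\,dx_1^2 + (t/t_1)^{2\kappa}(dx_2^2+dx_3^2). \]
The operator $t^2\SR$ has the simple eigenvalue $1/4$. Its other eigenvalues are $-\kappa/2$, $-\kappa(\kappa-1)$ and $-\kappa^2$. The metric is thus admissible. Its shape operator at $t_1$ lies strictly between $0$ and $\Id$, so Lemma \ref{lem:gluing} attaches $C$ to $N$.

The meridian has length $L(t) = \ell\sqrt{t/t_1}$. We choose $t_0>0$ so small that $\dot L(t_0) > 2\pi$.

Set $\theta = 2\pi x_1/\ell$. For $b>0$, consider
\[ dr^2 + b^{-2}\sinh^2(br)\,d\theta^2 + c^2\cosh^2(br)(dx_2^2+dx_3^2), \qquad 0 \leq r \leq r_1. \]
This is a smooth metric on $D^2 \times \R^2$. The group $\Lambda/\Z v$ acts by rotations on the disc and by a lattice of translations on $\R^2$. The quotient is a copy of $D^2 \times T^2$ with meridian $v$. Its curvature operator has the eigenvalue $-b^2$ with multiplicity five, and the remaining eigenvalue is $-b^2\tanh^2(br) \leq 0$. It is therefore admissible.

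Choose $r_1$ and $c$ so that the boundary is isometric to the slice $t=t_0$ of $C$. The principal curvatures of this boundary are positive. As $b \to 0$, they tend to $2\pi/L(t_0)$, $0$ and $0$. The corresponding principal curvatures of $C$ are $\dot L(t_0)/L(t_0)$, $\kappa/t_0$ and $\kappa/t_0$, which are strictly larger. For small $b$, Lemma \ref{lem:gluing} applies once more. We do this at every cusp.
\end{proof}

\section{Simply connected examples in dimensions 5 and 6} \label{sec:56}

In this Section $\varepsilon=1$ and $n \in \{5,6\}$. We find a hyperbolic core whose fundamental group is normally generated by the boundary. We then close it with simply connected pieces.

\subsection{Right-angled polytopes}

We use the finite-volume right-angled polytopes $P^n \subset \NH^n$ described in \cite{PV}. The following facts are collected in \cite[Section 1]{IMM}:
\begin{itemize}
\item $P^4$, $P^5$ and $P^6$ have $10$, $16$ and $27$ facets, respectively. Each facet of $P^n$ is a copy of $P^{n-1}$.
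\item $P^5$ has $10$ ideal vertices and $P^6$ has $27$. Their links are cubes.
\item Let $\Gamma$ be the group generated by the reflections $r_F$ in the facets of $P^n$. Its commutator subgroup $\Gamma'$ has finite index and acts freely. All cusp sections of $\NH^n/\Gamma'$ are tori.
\end{itemize}

\begin{lemma} \label{lem:parabolic}
$\Gamma'$ is generated by its parabolic elements.
\end{lemma}
\begin{proof}
The number of pairs of non-adjacent facets is $16 \cdot 5/2 = 40$ in $P^5$, and $27 \cdot 10/2 = 135$ in $P^6$. Each ideal vertex provides $n-1$ such pairs, coming from opposite sides of its link. The two hyperplanes in such a pair share only that ideal point, so no pair is counted twice. This accounts for $10 \cdot 4 = 40$ and $27 \cdot 5 = 135$ pairs, respectively.

Any two facets are therefore either orthogonal or asymptotically parallel. The commutator $(r_Fr_{F'})^2$ is trivial in the first case and parabolic in the second. The conjugates of these commutators generate $\Gamma'$.
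\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{thm:56}]
Let $N$ be a core of $\NH^n/\Gamma'$. Let $Q$ be obtained from $D^2 \times T^{n-2}$ by surgery along disjoint interior circles that generate the fundamental group. Then $Q$ is simply connected and $\partial Q = T^{n-1}$. Glue a copy of $Q$ to each boundary component of $N$, and call the result $X$. By Lemma \ref{lem:parabolic} and van Kampen's theorem, $X$ is simply connected.

We claim that $Q$ is built from handles of index at most $4$. For $n=5$ this holds for any compact connected manifold with non-empty boundary. For $n=6$ we use Wall's theorem \cite{Wa}: if a pair $(Q,\partial Q)$ is $r$-connected and $r \leq \dim(Q)-4$, then $Q$ is obtained from a collar of $\partial Q$ by attaching handles of index greater than $r$. We apply it with $r=1$ and pass to the dual decomposition.

By Corollary \ref{cor:good}, Theorem \ref{thm:general} applies to $X$ with $d=4$. This proves the first statement.

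Finally, let $n=5$ and let $G$ be a finitely presented group. Take a closed $5$-manifold $Y$ with fundamental group $G$, and replace one copy of $Q$ by the interior connected sum $Q \# Y$. Theorem \ref{thm:general} still applies, and the resulting manifold has fundamental group $G$.
\end{proof}

\end{document}
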